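\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fl}{\mathfrak l}\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[Values of the iterated Euler function]
{The secondary factor in the number of values of the iterated Euler function}
\author{Claude}
\date{Autonomous unpublished manuscript}

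\maketitle

\section{Introduction}

Most integers are not values of Euler's function $\phi$, and each further application of $\phi$ thins out the range again. Let $\phi_k$ be the $k$th iterate of $\phi$, and let $V_k(x)$ be the number of distinct values of $\phi_k$ in $[1,x]$.

For $k=1$, Erd\H os \cite{E} showed that $V_1(x)=x/(\log x)^{1+o(1)}$. The factor hidden in the $o(1)$ was identified half a century later by Maier and Pomerance \cite{MaP}, who proved that
\begin{equation}\label{V1}
V_1(x)=\frac x{\log x}\exp\big((0.8178\ldots+o(1))(\log\log\log x)^2\big).
\end{equation}
Ford \cite{F} then found the order of magnitude of $V_1(x)$, and an asymptotic formula is given in the recent preprint \cite{O2}.

The case $k\ge2$ was raised in 1977 by Erd\H os and Hall \cite{EH}. They suggested that $V_k(x)=x/(\log x)^{k+o(1)}$ and proved the upper bound for $k=2$. Luca and Pomerance \cite{LP} showed that
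\[
V_k(x)\le\frac x{(\log x)^k}\exp\big(13k^{3/2}(\log\log x\,\log\log\log x)^{1/2}\big)
\]
for all $k$, and that $V_2(x)\gg x/(\log x)^2$. So even for $k=2$, these results allow the secondary factor $V_k(x)(\log x)^k/x$ to be anything from a constant to the exponential just displayed. For $k\ge3$ we know of no comparable unconditional lower bound in print.

In this paper we prove the analogue of \eqref{V1} for every iterate. The secondary factor has a different shape when $k\ge2$, and it exceeds every fixed power of the one in \eqref{V1}.

\begin{theorem}\label{main}
For each fixed integer $k\ge2$, we have
\[
V_k(x)=\frac x{(\log x)^k}\exp\bigg(\big(\sqrt{8(k-1)}+o(1)\big)
\sqrt{\frac{\log\log x}{\log\log\log x}}\,\bigg)
\]
as $x\to\infty$.
\end{theorem}

The constant has the following heuristic explanation. Consider integers $m=rq\le x$, where $q$ is a large prime. Such an $m$ should be a value of $\phi_{k-1}$ with probability about $(\log x)^{1-k}$. Hence coincidences among the numbers $\phi(m)$ cost nothing until about $(\log x)^{k-1}$ of the $m$ share a value. The integers $r$ for which $\phi(r)$ has at most $T$ prime factors have reciprocal sum about $e^{2\sqrt T}$. A typical one has about $\sqrt T$ prime factors and shares its $\phi$-value with about $T^{T/2}$ others. Solving $T^{T/2}=(\log x)^{k-1}$ leads to the theorem.

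For the lower bound we need many chains of primes $q_{i+1}=2aq_i+1$ with very small multipliers $a$. We find them by the determinant method of the OpenAI preprint \cite{O1}, which has its roots in work of Helfgott and Radziwi\l\l\ \cite{HeR} and Pilatte \cite{Pi} and has been developed further in \cite{JLL}, \cite{Li}, and \cite{LWW}. The multipliers in \cite{O1} are products of primes exceeding $\exp((\log x)^{0.1})$, and these are too large for us because they create too many coincidences. We therefore prove a version with multipliers of size $(\log x)^{O(1)}$, in which the matrix Chernoff inequality replaces the combinatorial analysis of repeated primes. No result from these preprints is assumed.

\section{Notation, plan of the proof, and preliminaries}

Throughout, $x$ is large and
\[
L=\log x,\qquad y=\log\log x,\qquad \Delta=(y/\log y)^{1/2}.
\]
We reserve $p$ and $\ell$ for primes, and also $q$ until the end of Section~4. The functions $\omega$ and $\Omega$ count prime factors without and with multiplicity, and $P^+(n)$ is the largest prime factor of $n$. We fix $k\ge2$ and $0<\ep<1/20$, and put
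\[
\lambda_+=2(k-1)(1+5\ep),\qquad \lambda_-=2(k-1)(1-\ep).
\]
Implied constants may depend on all fixed parameters.

We begin with the upper bound. Let $Z=\exp\exp(y^{1/2+\ep})$, let $\omega^*$ and $\Omega^*$ count only the prime factors in $(L^{k+1},Z]$, and define the additive function
\[
g(m)=\sum_{p\mid m,\ p\le Z}\omega^*(p-1).
\]
Call $n$ \emph{ordinary} if
\begin{itemize}
\item the number $v=\phi_k(n)$ satisfies $v\le x$, $P^+(v)>x^{1/y^2}$, and $\Omega^*(v)\le y$, and
\item none of $n,\phi(n),\dots,\phi_{k-1}(n)$ is divisible by the square of a prime exceeding $L^{k+1}$.
\end{itemize}
When $g(\phi_{k-1}(n))$ is large we count the values $\phi_k(n)$, and when it is small we count the integers $n$ themselves.

\begin{prop}\label{many}
Only $O(x/L^k)$ integers up to $x$ have the form $\phi_k(n)$ where either $n$ is not ordinary or $g(\phi_{k-1}(n))>\lambda_+\Delta^2$.
\end{prop}

\begin{prop}\label{few}
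The number of ordinary $n$ with $g(\phi_{k-1}(n))\le\lambda_+\Delta^2$ is at most $xL^{-k}\exp((2\sqrt{\lambda_+}+o(1))\Delta)$.
\end{prop}

The primes needed for the lower bound come from the next statement, which is proved in Sections 5--7.

\begin{prop}\label{mult}
For each $A>0$ there is a $C\ge1$ such that, for every large $x$, some number $Y_0\in[1,L^C]$ has the following property. If $x^{2/3}\le H\le x$, then for all but $O(H/L^A)$ even integers $h\le H$ there are at least $Y_0/(Ly^C)$ positive integers $a\le Y_0$ with $ah+1$ prime.
\end{prop}

Let $C$ be the constant belonging to $A=k$. Let $\cR$ be the set of squarefree $r>1$ such that $\omega(r)\le\sqrt y$, $\Omega(\phi(r))\le\lambda_-\Delta^2$, and $y^{1/4}<\log\log p\le y^{2/3}$ for each $p\mid r$. Thus $r=x^{o(1)}$, while the prime factors of $r$ exceed any fixed power of $L$. Put $S=\sum_{r\in\cR}1/r$. Define completely additive functions $\Omega_j$ by $\Omega_0=\Omega$ and $\Omega_{j+1}(p)=\Omega_j(p)+\Omega_j(p-1)$, so that
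\begin{equation}\label{Omegaj}
\Omega_j(n)\le\Omega_{j+1}(n),\qquad \Omega_j(\phi(n))\le\Omega_{j+1}(n).
\end{equation}
A \emph{type} is a tuple $(r,a_1,\dots,a_{k-1})$ with $r\in\cR$, $1\le a_i\le L^C$, and $\Omega_k(2a_i)\le y^{1/5}$. A \emph{chain} is a type together with a prime $q_0>\sqrt x$ such that
\begin{equation}\label{chain}
q_1=2a_1rq_0+1,\qquad q_i=2a_iq_{i-1}+1\quad(2\le i\le k-1)
\end{equation}
are all primes not exceeding $x$. Its \emph{value} is $\phi_k(q_{k-1})$. We show that there are many chains and that their values seldom coincide.

\begin{prop}\label{chains}
We have $S\ge\exp((2\sqrt{\lambda_-}+o(1))\Delta)$, and the number of chains is at least $xSL^{-k}y^{-O(1)}$.
\end{prop}

\begin{prop}\label{pairs}
At most $xSL^{-k}e^{o(\Delta)}$ ordered pairs of chains have equal values.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{chains} and \ref{pairs} and Cauchy's inequality, the chains have at least $xSL^{-k}e^{o(\Delta)}$ distinct values. Together with Propositions \ref{many} and \ref{few}, this gives
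\[
2\sqrt{\lambda_-}+o(1)\le\frac1\Delta\log\frac{V_k(x)L^k}x\le2\sqrt{\lambda_+}+o(1).
\]
Both $2\sqrt{\lambda_-}$ and $2\sqrt{\lambda_+}$ tend to $\sqrt{8(k-1)}$ as $\ep\to0$.
\end{proof}

We now record some standard estimates. Since $n/\phi(n)\ll\log\log n$, the inequality $\phi_k(n)\le x$ implies $n\le xy^{k+1}$. The Brun--Titchmarsh inequality gives
\begin{equation}\label{BT}
\sum_{p\le u,\ d\mid p-1}\frac1{p-1}\ll\frac{\log\log u}{\phi(d)}\qquad(u\ge16).
\end{equation}
Given a fixed number $j$ of distinct polynomials $A_it+B_i$, with integer coefficients $1\le A_i\le x^{O(1)}$ and $0\le B_i\le x^{O(1)}$, we have
\begin{equation}\label{sieve}
\#\{1\le t\le T\colon \text{every $A_it+B_i$ is prime}\}\ll Ty^j/(\log T)^j\qquad(T\ge2).
\end{equation}
This is Brun's sieve \cite[Chapter 2]{HR}, unless two of the polynomials are proportional or one is imprimitive, in which case the count is $O(1)$. The number of integers up to $x$ with no prime factor above $x^{1/u}$ is $O(xe^{-u/2})$ when $2\le x^{1/u}\le x$; see \cite[Chapter III.5]{Te}. Finally, Rankin's trick gives, for $1\le\rho\le y$,
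\begin{equation}\label{rankin}
\sum_{\substack{P^+(w)\le Z\\ \Omega^*(w)>T}}\frac1w
\le\rho^{-T}\prod_{p\le L^{k+1}}\Big(1-\frac1p\Big)^{-1}
\prod_{L^{k+1}<p\le Z}\Big(1-\frac\rho p\Big)^{-1}
\le\rho^{-T}\exp\big(O(\rho y^{1/2+\ep})\big).
\end{equation}

\section{Preimages with many or few prime factors}

For a set $\cE$ of primes, let $\omega_\cE(n)$ be the number of members of $\cE$ that divide $n$, and let $E(u)=\sum_{q\in\cE,\,q\le u}1/q$.

\begin{lemma}\label{shifted}
Uniformly for $u_0\ge3$, $0\le\rho\le1$, $0<\delta<1$, and all $\cE$, we have
\[
\sum_{u_0<p\le x^2}\frac{\rho^{\omega_\cE(p-1)}}p\ll ye^{-(1-\rho)E(u_0)},\qquad
\sum_{\substack{u_0<p\le x^2\\ \omega_\cE(p-1)\le(1-\delta)E(p)}}\frac1p\ll ye^{-\delta^2E(u_0)/2}.
\]
\end{lemma}

\begin{proof}
By Brun's sieve, for any set $\cE'$ of primes up to $u$, the number of $p\le u$ with $\omega_{\cE'}(p-1)=0$ is $\ll(u/\log u)\prod_{q\in\cE'}(1-1/q)$. Put each member of $\cE$ up to $u$ into $\cE'$ independently with probability $1-\rho$. Taking expectations gives
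\[
\sum_{p\le u}\rho^{\omega_\cE(p-1)}\ll\frac u{\log u}e^{-(1-\rho)E(u)}.
\]
Now take $\rho=1-\delta$. Since $\delta+(1-\delta)\log(1-\delta)\ge\delta^2/2$, the number of $p\le u$ with $\omega_\cE(p-1)\le(1-\delta)E(u)$ is $\ll(u/\log u)e^{-\delta^2E(u)/2}$. Both assertions follow on summing over dyadic intervals.
\end{proof}

Let $\cD$ be the set of squarefree $b$ composed of primes in $(Z,x^2]$ with $\sum_{p\mid b}\omega^*(p-1)\le y$. With $\theta=2y^{-1/2-\ep}\log y$, the first part of Lemma \ref{shifted} gives
\begin{equation}\label{Dsum}
\sum_{b\in\cD}\frac1b\le\exp\bigg(\theta y+\sum_{Z<p\le x^2}\frac{e^{-\theta\omega^*(p-1)}}p\bigg)
\ll e^{\theta y}=e^{o(\Delta)}.
\end{equation}
If $n$ is ordinary, then every divisor of $\phi_{k-1}(n)$ composed of primes above $Z$ lies in $\cD$.

\begin{proof}[Proof of Proposition \ref{many}]
There are $O(x/L^k)$ integers $v\le x$ with $P^+(v)\le x^{1/y^2}$. By \eqref{rankin} with $\rho=e^{k+1}$, the same bound holds for those with $\Omega^*(v)>y$. There are also $O(x/L^k)$ integers up to $xy^{k+1}$ divisible by the square of a prime above $L^{k+1}$, and for each $j<k$ the number $\phi_j(n)$ determines $\phi_k(n)$. This disposes of the $n$ that are not ordinary.

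Suppose now that $n$ is ordinary and that $m=\phi_{k-1}(n)$ has $g(m)>\lambda_+\Delta^2$. Write $m=abq$, where $q=P^+(m)>x^{1/y^2}$, $P^+(a)\le Z$, and $b\in\cD$. Then $\phi(m)=w\phi(b)(q-1)$, where $w=\phi(a)$ has $P^+(w)\le Z$ and $\Omega^*(w)>\lambda_+\Delta^2$. Given $w$ and $b$, there are $\ll xy^3/(wbL)$ choices for $q$. We sum over $b$ using \eqref{Dsum}, and over $w$ using \eqref{rankin} with $\rho=y^{1/2-2\ep}$. The number of values $\phi(m)$ is therefore at most
\[
xL^{-1-\lambda_+(1/2-2\ep)+o(1)}.
\]
This is $O(x/L^k)$, because $(1+5\ep)(1-4\ep)>1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{few}]
Let $n$ be one of the integers to be counted, and put $m_i=\phi_{k-1-i}(n)$, so that $m_{k-1}=n$ and $m_{i-1}=\phi(m_i)$. As in \cite{EH} and \cite{LP}, we trace the prime $q_0=P^+(m_0)>x^{1/y^2}$ back to $n$. Since $q_0\mid\phi(m_1)$ and $q_0^2\nmid m_1$, some prime $q_1=d_1q_0+1$ divides $m_1$. Continuing, we find primes $q_i=d_iq_{i-1}+1$ dividing $m_i$ for $1\le i\le k-1$, and we write $n=d_kq_{k-1}$.

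Then $d_i\mid m_{i-1}$ for $1\le i\le k$. Moreover $q_0d_1\cdots d_k\le xy^{k+1}$, and these numbers determine $n$. By \eqref{sieve}, the number of $n$ is at most
\begin{equation}\label{product}
\frac{xy^{O(1)}}{L^k}\prod_{i=1}^k\sum_{d_i}\frac1{d_i},
\end{equation}
where each sum runs over the values of $d_i$ that occur.

We have $d_1=ab$ with $b\in\cD$, $P^+(a)\le Z$, and $g(a)\le\lambda_+\Delta^2$. With $\theta=1/(\sqrt{\lambda_+}\,\Delta)$,
\[
\sum_a\frac1a\le\exp\bigg(\frac1\theta+\sum_{p\le Z}\frac{e^{-\theta\omega^*(p-1)}}{p-1}\bigg).
\]
Fix a small $\delta>0$. The primes with $\log\log p\le y^{1/4}$ contribute $O(y^{1/4})$ to the last sum. By Lemma \ref{shifted}, the other primes $p\le Z$ with $\omega^*(p-1)<(1-2\delta)\log\log p$ contribute $O(1)$. By Mertens' theorem, the rest contribute at most
\[
\sum_p\frac{(\log p)^{-(1-2\delta)\theta}}{p-1}=\frac1{(1-2\delta)\theta}+O(1).
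\]
As $\delta$ is arbitrary, this and \eqref{Dsum} give $\sum1/d_1\le\exp((2\sqrt{\lambda_+}+o(1))\Delta)$.

It remains to show that the other sums in \eqref{product} are at most $e^{o(\Delta)}$. Put $T=y^{2/5}$, let $\cE_0$ be the set of primes in $(L^{k+1},Z]$, and let
\[
\cE_{i+1}=\{p>L^{k+1}\colon\omega_{\cE_i}(p-1)\ge T\}.
\]
We claim that for $1\le i\le k$, the primes up to $x^2$ outside $\cE_i$ have reciprocal sum $O(T)$. Indeed, there is a $u_0$ with $\log\log u_0\ll T$ such that the members of $\cE_{i-1}$ up to $u_0$ have reciprocal sum at least $2T$. This is clear for $i=1$, and otherwise it follows from the claim for $i-1$. Lemma \ref{shifted} with $\delta=1/2$ then shows that the primes in $(u_0,x^2]$ outside $\cE_i$ contribute $O(1)$.

Since $\Omega^*(\phi(m_0))\le y$, we have $\omega_{\cE_1}(m_0)\le y/T$. Since no member of $\cE_i$ divides $m_{i-1}$ twice, we have $\omega_{\cE_{i+1}}(m_i)\le\omega_{\cE_i}(m_{i-1})/T$. Thus $\omega_{\cE_i}(d_i)\le y^{1/5}$ for $i\ge2$, and
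\[
\sum_{d_i}\frac1{d_i}\le e^{O(T)}\bigg(1+\sum_{p\le x^2}\frac1{p-1}\bigg)^{y^{1/5}}=e^{o(\Delta)}.\qedhere
\]
\end{proof}

\section{Chains of primes and their values}

In this section we assume Proposition \ref{mult}. We first check that the condition on $\Omega_k(2a_i)$ discards little. The device of controlling iterates of $\phi$ by additive functions built from nested shifted primes, and summing with \eqref{BT}, is used in \cite{EGPS} and \cite{MP}.

\begin{lemma}\label{moments}
For fixed integers $j\ge0$ and $s\ge1$, we have $\sum_{a\le2L^C}\Omega_j(a)^s/a\ll y(\log y)^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\sigma_j=1+\sum_{p\le2L^C}\Omega_j(p)^s/p$, so that $\sigma_0\ll\log y$. The number $\Omega_j(a)^s$ is the sum of $\Omega_j(p_1)\cdots\Omega_j(p_s)$ over all $s$-tuples of prime powers $p_i^{\nu_i}$ whose least common multiple $d$ divides $a$. Grouping equal primes shows that the sum of $\Omega_j(p_1)\cdots\Omega_j(p_s)/\phi(d)$ over all tuples with $p_i\le2L^C$ is $O(\sigma_j^s)$. So the sum in the lemma is $O(y\sigma_j^s)$. The same expansion of $\Omega_j(p-1)^s$, together with \eqref{BT}, gives $\sigma_{j+1}\ll\sigma_j^s\log y$. The lemma follows by induction.
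\end{proof}

\begin{proof}[Proof of Proposition \ref{chains}]
Fix a small $\delta>0$, and put $\theta=1/(\sqrt{\lambda_-}\,\Delta)$ and $t(p)=\log\log p$. By a theorem of Erd\H os \cite{E} (see also \cite{EP}), the primes with $\Omega(p-1)\le(1+\delta)t(p)$ have relative density $1$. Summing over those with $y^{1/4}<t(p)\le y^{2/3}$, we obtain
\[
I_i:=\sum_p\frac{t(p)^ie^{-\theta t(p)}}p\sim\frac{i!}{\theta^{i+1}}\qquad(i=0,1,2).
\]
Draw $j=\lfloor(1-3\delta)/\theta\rfloor$ of these primes independently, choosing $p$ with probability $e^{-\theta t(p)}/(pI_0)$. With probability $1-o(1)$ they are distinct and, by Chebyshev's inequality, $\sum t(p)$ differs from $j/\theta$ by at most $\delta j/\theta$. Their product $r$ then lies in $\cR$, and each such $r$ has probability at most $j!\,e^{-(1-\delta)j}/(rI_0^j)$. Since $I_0\ge j$,
\[
S\gg e^{(1-\delta)j}j^j/j!=e^{(2-\delta+o(1))j}.
\]
Letting $\delta\to0$ proves the first assertion.

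To count chains, ignore for the moment the condition on $\Omega_k(2a_i)$. Put $x_i=x/(4Y_0)^{k-1-i}$. Let $\cH_0$ be the set of numbers $2rq_0\le x_0$ with $r\in\cR$ and $q_0>\sqrt x$ prime, so that $\#\cH_0\gg x_0S/L$. Let $\cH_{i+1}$ consist of the numbers $2q$ with $q=ah+1$ prime, $a\le Y_0$, and $h\in\cH_i$. Then $\cH_{i+1}\subset[1,x_{i+1}]$. The prime $q$ determines $h$, since $h/2$ is the product of the prime factors of $q-1$ above $L^C$. Applying Proposition \ref{mult} repeatedly, we find that
\[
\#\cH_i\gg\frac{x_iS}{L^{i+1}y^{Ci}}\qquad(0\le i\le k-1),
\]
because for $i\le k-2$ the $O(x_i/L^k)$ exceptional $h$ form a negligible part of $\cH_i$. Thus \eqref{chain} has $\gg xSL^{-k}y^{-Ck}$ solutions.

By \eqref{sieve}, a given tuple $(r,a_1,\dots,a_{k-1})$ occurs in $\ll xy^k/(ra_1\cdots a_{k-1}L^k)$ solutions. By Lemma \ref{moments}, the solutions with some $\Omega_k(2a_i)>y^{1/5}$ therefore number $\ll xSL^{-k}y^{2k-s/5}$ for each fixed $s$. We take $s$ large.
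\end{proof}

Given a type, put $c_k=1$ and $c_i=2a_i\phi(c_{i+1})$ for $1\le i<k$. Each $c_i$ is at most $L^{O(1)}$, and so is coprime to $r$ and to the primes of the chain. Hence $\phi_{k-1}(q_{k-1})=c_1rq_0$, and the value of the chain is
\[
w(q_0-1),\qquad\text{where }w=\phi(c_1)\phi(r)=x^{o(1)}.
\]
By \eqref{Omegaj} we have $\Omega(\phi(c_1))\le\sum_i\Omega_i(2a_i)\le ky^{1/5}$. Also $w\gg ra_1\cdots a_{k-1}/y^k$, so that
\begin{equation}\label{wsum}
\sum_{\text{types}}\frac1w\ll Sy^{2k}.
\end{equation}
We write $r',a_i',c_i',w'$ for the quantities belonging to a second type.

\begin{lemma}\label{gcd}
\textup{(a)} At most $e^{o(\Delta)}$ tuples $(a_1,\dots,a_{k-1})$ occurring in types have a given value of $\phi(c_1)$.

\textup{(b)} For each type we have $\sum\gcd(w,w')/w'\le L^{k-1}$, the sum being over all second types.
\end{lemma}

\begin{proof}
Suppose that $\Omega(v)\le T$, where $T\ge1$. Then $v$ has at most $2^T$ divisors. Any $m$ with $\phi(m)=v$ has $\Omega(m)\le T+1$, and each divisor of $v$ is the $\phi$-value of at most two prime powers, so there are at most $e^{O(T^2)}$ such $m$. Starting from $\phi(c_1)$, we choose in turn $c_1$, its divisor $\phi(c_2)$, then $c_2$, and so on. There are $e^{O(y^{2/5})}$ choices in all, which proves (a).

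For (b), let $r'=p_1\cdots p_j$, where $j\le\sqrt y$. We can write $\gcd(w,w')=d_0d_1\cdots d_j$ with $d_0\mid\phi(c_1')$ and $d_i\mid p_i-1$. There are at most $(j+2)^{\Omega(w)}$ tuples $(d_0,\dots,d_j)$ whose product divides $w$. Fix one. By (a), the sum of $d_0/\phi(c_1')$ over the choices of the $a_i'$ is at most $e^{o(\Delta)}$. By \eqref{BT}, the sum of $d_i/(p_i-1)$ over $p_i$ is $O(y^2)$. Since $\Omega(w)\le\lambda_-\Delta^2+ky^{1/5}$, the sum in (b) is at most
\[
(\sqrt y+2)^{\Omega(w)}y^{O(\sqrt y)}\le L^{\lambda_-/2+o(1)}\le L^{k-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pairs}]
We count the pairs of chains with $w(q_0-1)=w'(q_0'-1)$. Write $q_i=A_iq_0+B_i$. Here $(A_0,B_0)=(1,0)$, while for $i\ge1$ we have $A_i=2^ia_1\cdots a_ir$ and $1\le B_i\le L^{O(1)}$.

Suppose first that $w=w'$ and $r=r'$. Then $q_0=q_0'$, and by Lemma \ref{gcd}(a) the first chain leaves at most $e^{o(\Delta)}$ choices for the second. By \eqref{sieve} and \eqref{wsum} there are at most $xSL^{-k}y^{O(1)}$ chains, so these pairs are acceptable.

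Suppose next that $w=w'$ and $r\ne r'$. Again $q_0=q_0'$. Since $A_i$ determines $r$ when $i\ge1$, the two chains consist of $2k-1$ distinct polynomials in $q_0\le1+x/w$. So two given types yield $\ll xy^{2k}/(wL^{2k-1})$ pairs. By Lemma \ref{gcd}(b), at most $L^{k-1}$ second types have $w'=w$. By \eqref{wsum}, the total is at most $xSL^{-k}y^{O(1)}$.

Finally suppose that $w\ne w'$, and let $d=\gcd(w,w')$. Then $q_0=1+tw'/d$ and $q_0'=1+tw/d$ for an integer $t\le xd/(ww')$. We claim that the $2k$ resulting polynomials in $t$ are distinct. If $q_i$ and $q_j'$ were the same polynomial, then
\[
A_iw'=A_j'w,\qquad A_i+B_i=A_j'+B_j'.
\]
If one of $i,j$ is $0$, the second equation shows that both are, and then $w=w'$. Otherwise the first equation expresses $r\phi(r')/(r'\phi(r))$ as a ratio of integers of size $L^{O(1)}$. This forces $r=r'$, since the largest prime dividing exactly one of $r,r'$ cannot cancel from this fraction. Then $r\mid B_i-B_j'$, so $B_i=B_j'$ and $A_i=A_j'$, and again $w=w'$. This proves the claim.

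By \eqref{sieve}, two given types now yield $\ll xy^{2k}d/(ww'L^{2k})$ pairs. By Lemma \ref{gcd}(b) and \eqref{wsum}, the total is at most $xSL^{-k-1}y^{O(1)}$.
\end{proof}

\section{Small multipliers and the reduction to a determinant equation}

We turn to Proposition \ref{mult}. Write $e(\theta)=e^{2\pi i\theta}$. By the estimates of Kusmin--Landau and van der Corput \cite[Chapter 8]{IK}, there is an absolute constant $\eta\in(0,1/60)$ such that
\begin{equation}\label{vdC}
\sum_{N<n\le2N}n^{it}\ll\frac N{1+|t|}+N^{1-60\eta}\qquad(|t|\le2N^{20}).
\end{equation}
Let $K$ be a fixed integer, large in terms of $A$, and put
\[
B=L^{K^2},\qquad Q=B^3,\qquad P=B^{100/\eta},\qquad Y=BP.
\]
Let $\cS$ be the set of primes in $(L^K,2L^K]$, let $\cB$ be the set of products of $K$ distinct members of $\cS$, and let $\cP$ be the set of primes in $(P,2P]$. Our multipliers form the set
\[
\cA=\{bp\colon b\in\cB,\ p\in\cP\}\subset(Y,Y_0],\qquad Y_0=2^{K+1}Y,
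\]
and $\#\cA\gg Y/y^{K+1}$. Call an integer \emph{rough} if it has no prime factor up to $Y^2$, and let $\nu$ be the indicator function of the rough integers.

The Vinogradov--Korobov zero-free region for Dirichlet $L$-functions (see \cite[Chapter 9]{M}) and Siegel's theorem give the following standard estimate. For each fixed $A'$, we have $\sum_{n\le u}\mu(n)\chi(n)n^{-it}\ll u(\log u)^{-A'}$, uniformly for $u\ge x^{1/20}$, $|t|\le x^2$, and characters $\chi$ of modulus at most $Q$. Now $\mu\nu$ is the convolution of $\mu$ with the indicator function of the integers $d$ with $P^+(d)\le Y^2$. These $d$ have reciprocal sum $O(y)$, and by Rankin's trick those above $\sqrt u$ have reciprocal sum at most $u^{-1/(4\log Y)}y^{O(1)}$. So for the same $\chi$ and $t$ and each fixed $A'$,
\begin{equation}\label{mobius}
\sum_{n\le u}\mu(n)\nu(n)\chi(n)n^{-it}\ll u(\log u)^{-A'}\qquad(u\ge x^{1/10}).
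\end{equation}

Let $M,N\ge x^{1/10}$ and $X=MN\le x^{3/2}$. Let $\alpha$ be the restriction of $\mu\nu$ to $(M,2M]$. Let $\beta$ be a real function with $|\beta|\le1$, supported on the rough integers in $(N,2N]$, and let $G=\alpha*\beta$. We shall show that
\begin{equation}\label{typeII}
\sum_{\substack{a_1,a_2\in\cA\\ (a_1,a_2)=1}}\ \sum_{h\ge1}G(a_1h+1)G(a_2h+1)\ll XYL^{1-K/8}.
\end{equation}

We set this up as in \cite{O1}. For coprime $a_1,a_2$, the pairs $(n_1,n_2)=(a_2h+1,a_1h+1)$ are exactly the solutions of $a_1n_1-a_2n_2=a_1-a_2$ with $n_1,n_2>1$. Write $a_i=b_ip_i$. Since $p_1\ne p_2$, the sum in \eqref{typeII} is four times the average, over all ordered partitions $\cP=\cP_1\cup\cP_2$, of its part with $p_1\in\cP_1$ and $p_2\in\cP_2$. Fix such a partition. Fix also a smooth, even, compactly supported function $\psi$ with $0\le\psi\le1$ that equals $1$ on $[-2^{K+1},2^{K+1}]$. For $\mathfrak a\subset\R/\Z$ put
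\[
\Sigma(\mathfrak a)=\sum_{\substack{b_1,b_2\in\cB\\ (b_1,b_2)=1}}\ \sum_{\substack{p_1\in\cP_1\\ p_2\in\cP_2}}\ \sum_{n_1,n_2}
G(n_1)G(n_2)\psi(t/Y)\int_{\mathfrak a}e(\theta(t-a_1+a_2))\,d\theta,
\]
where $t=a_1n_1-a_2n_2$. The part to be estimated is $\Sigma(\R/\Z)$. Let $\fM$ be the set of $\theta$ within $2Q/Y$ of a fraction with denominator at most $Q$, and let $\fm$ be its complement. The measure of $\fM$ is $O(Q^3/Y)$. The estimate \eqref{typeII} follows from the next two propositions, which are proved in Sections 6 and 7.

\begin{prop}\label{major}
We have $\Sigma(\fM)\ll XY/B$.
\end{prop}

\begin{prop}\label{minor}
We have $\Sigma(\fm)\ll XYL^{1-K/8}$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{mult}]
It suffices to treat $H<h\le2H$, where now $\sqrt x\le H\le x$. For a real function $F$ put
\[
\|F\|^2=\sum_{H<h\le2H}\Big(\sum_{a\in\cA}F(ah+1)\Big)^2.
\]
There are $O(Y^2/L^K)$ pairs $a_1,a_2\in\cA$ with a common factor. The divisor function satisfies $\sum_h\tau(ah+1)^2\ll HL^3$, by Shiu's theorem \cite{Sh}. So if $F(n)\ll L\tau(n)$, these pairs contribute $O(HY^2L^{5-K})$ to the expansion of $\|F\|^2$.

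Let $V=x^{1/10}$. For $n>V$, Vaughan's identity reads
\[
\Lambda(n)=\sum_{d\mid n}(\gamma_d\log n-\gamma_d')+\sum_{\substack{mm'=n\\ m,m'>V}}\mu(m)\sum_{\substack{l\mid m'\\ l>V}}\Lambda(l).
\]
Here $\gamma_d=\mu(d)$ for $d\le V$, $\gamma_d=0$ for $d>V$, and $\gamma_d'=\gamma_d\log d+\sum_{l\mid d,\,l\le V}\gamma_{d/l}\Lambda(l)$. Multiply the identity by $\nu(n)$. For $n\asymp HY$, the second sum becomes a sum of $O(L)$ functions, each of which is $O(L)$ times a function $G$ as above with $X\asymp HY$. By \eqref{typeII}, its squared norm is $O(HY^2L^{5-K/8})$.

We now treat the first sum. Let $c>0$ be a small absolute constant, let $\nu_1$ be the indicator function of the integers with no prime factor up to $P^c$, and let $\vartheta=\prod_{P^c<\ell\le Y^2}(1-1/\ell)$. Given real numbers $\xi_d=O(1)$ supported on the rough $d\le V^2$, put
\[
F(n)=\nu(n)\sum_{d\mid n}\xi_d-\vartheta\nu_1(n)\sum_d\frac{\xi_d}d.
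\]
We claim that for $a_1\ne a_2$ in $\cA$ and every interval $I\subset(H,2H]$,
\begin{equation}\label{typeI}
\sum_{h\in I}F(a_1h+1)F(a_2h+1)\ll HL^2P^{-c}.
\end{equation}
Let each of $\nu',\nu''$ be $\nu$ or $\nu_1$, with exactly $j$ of them equal to $\nu$. If $d_1,d_2\le V^2$ are rough and coprime, then $H/(d_1d_2)\ge x^{1/10}$, and the fundamental lemma of the sieve gives
\[
\sum_{\substack{h\in I\\ d_1\mid a_1h+1,\ d_2\mid a_2h+1}}\nu'(a_1h+1)\nu''(a_2h+1)=\frac{\sigma\vartheta^j|I|+O(HP^{-c})}{d_1d_2}.
\]
Here $\sigma=\sigma(a_1,a_2)\le1$ is the product of the local densities at the primes up to $P^c$. We have used the fact that only $O(1)$ larger primes divide $a_1a_2(a_1-a_2)$. If $d_1,d_2$ are rough but not coprime, the sum is empty, since $0<|a_1-a_2|<Y^2$. The sum of $1/(d_1d_2)$ over such pairs is $O(L^2/Y^2)$. So on expanding \eqref{typeI} we obtain four main terms $\pm\sigma\vartheta^2|I|(\sum\xi_d/d)^2$, which cancel. This proves the claim.

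We apply \eqref{typeI} with $\xi_d=\nu(d)\gamma_d'/L$ and with $\xi_d=\nu(d)\gamma_d$, inserting the factors $\log(a_ih+1)$ by partial summation in the second case. Altogether we obtain
\begin{equation}\label{variance}
\|\nu\Lambda-\Lambda^\sharp\|^2\ll HY^2L^{5-K/8},\qquad
\Lambda^\sharp(n)=\vartheta\nu_1(n)\sum_d\frac{\nu(d)(\gamma_d\log n-\gamma_d')}d.
\end{equation}
The series $\sum\mu(d)\nu(d)d^{-s}$ equals $\zeta(s)^{-1}\prod_{\ell\le Y^2}(1-\ell^{-s})^{-1}$. Its value and derivative at $s=1$, together with \eqref{mobius}, give
\[
\sum_d\frac{\nu(d)\gamma_d}d\ll L^{-2},\qquad
-\sum_d\frac{\nu(d)\gamma_d\log d}d=\prod_{\ell\le Y^2}\Big(1-\frac1\ell\Big)^{-1}+O(L^{-2}).
\]
Hence $\Lambda^\sharp(n)\gg\nu_1(n)\log P$ for the $n$ in question.

Now let $h$ be even and $b\in\cB$. For $\nu_1(bph+1)$ to equal $1$, the prime $p$ must avoid at most one reduced class modulo each odd prime up to $P^c$. If $c$ is small enough, the fundamental lemma and the Bombieri--Vinogradov theorem show that $\gg P/(\log P)^2$ primes $p\in\cP$ do so, uniformly in $b$ and $h$. Thus $\sum_a\Lambda^\sharp(ah+1)\gg\#\cA$ for every even $h$. By \eqref{variance}, we have $\sum_a\Lambda(ah+1)\gg\#\cA$ for all but $O(HL^{6-K/8})$ even $h$. Only $O(Y\sqrt{HY})$ values of $h$ make some $ah+1$ a proper prime power. Each remaining $h$ gives $\gg\#\cA/L$ primes, and the proposition follows on taking $K\ge8(A+6)$.
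\end{proof}

\section{The major arcs}

Here we use the method of Matom\"aki and Radziwi\l\l\ \cite{MR}, with $p_1$ as the short prime variable.

\begin{proof}[Proof of Proposition \ref{major}]
Fix $b_1,b_2$ and $\theta=j/q+\theta'$, where $q\le Q$ and $|\theta'|\le2Q/Y$. Let
\[
g_i(n)=\sum_{p\in\cP_i,\ p\mid n}e((-1)^i\theta b_ip)G(n/p).
\]
These functions are supported on integers $n\asymp PX$ coprime to $q$. They are bounded by the ternary divisor function, so $\sum|g_i(n)|^2\ll PXL^8$. It suffices to show that
\[
T:=\sum_{n_2}|g_2(n_2)|\,\bigg|\sum_ng_1(n)e(\theta b_1n)\psi\Big(\frac{b_1n-b_2n_2}Y\Big)\bigg|\ll XP^2B^{-10},
\]
since then $\Sigma(\fM)\ll(Q^3/Y)B^2\cdot XP^2B^{-10}=XY/B$.

For $n$ coprime to $q$, we write $e(jb_1n/q)$ as a combination of at most $Q$ characters $\chi$ modulo $q$, with coefficients bounded by $1$. The remaining weight $e(\theta'b_1n)\psi((b_1n-b_2n_2)/Y)$ has derivative $O(Q/P)$ and is supported within $O(P)$ of $b_2n_2/b_1$. Put
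\[
S_\chi(\xi,\delta)=\sum_{\xi<n\le\xi e^\delta}g_1(n)\chi(n).
\]
If $\xi$ lies to the left of this support and within $O(P)$ of it, partial summation bounds the inner sum in $T$ by
\[
\ll QX\sum_\chi\int_0^{O(1/X)}|S_\chi(\xi,\delta)|\,d\delta.
\]
We average over $\xi$ in an interval of length $P$, noting that each $\xi$ is used for $O(P)$ values of $n_2$. Cauchy's inequality and Plancherel's theorem in the variable $\log\xi$ then give
\begin{equation}\label{TI}
T\ll Q^2PXL^4\max_\chi I_\chi^{1/2},\qquad
I_\chi=\int_\R|F_0(t)F_\alpha(t)F_\beta(t)|^2\min\{X^{-2},t^{-2}\}\,dt.
\end{equation}
Here $F_0(t)=\sum_{p\in\cP_1}e(-\theta b_1p)\chi(p)p^{-it}$ and $F_\alpha(t)=\sum\alpha(m)\chi(m)m^{-it}$, and $F_\beta$ is defined similarly.

The mean value theorem for Dirichlet polynomials gives $\int_{-u}^u|F_\alpha F_\beta|^2\,dt\ll(u+X)XL^3$. So the range $|t|>PX$ contributes $O(PL^3)$ to $I_\chi$, and the $t$ with $|F_0(t)|\le P^{1-\eta}$ contribute $O(P^{2-2\eta}L^3)$. What remains is
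\begin{equation}\label{rest}
\ll X^{-2}P^2\sum_{t\in\cT}|F_\alpha(t)F_\beta(t)|^2,
\end{equation}
where $\cT$ is a $1$-spaced subset of $[-x^2,x^2]$ on which $|F_0|>P^{1-\eta}$.

By \cite[Lemma 8]{MR}, if $|a_p|\le1$, then a $1$-spaced subset of $[-u,u]$ on which $|\sum_{P<p\le2P}a_pp^{-1-it}|\ge1/v$ has
\[
\ll u^{2\log v/\log P}v^2\exp(2\log u\log\log u/\log P)
\]
elements. With $u=x^2$ and $v=2P^\eta$, this gives $\#\cT\ll x^{6\eta}\le N^{60\eta}$. By the Hal\'asz--Montgomery duality argument and \eqref{vdC},
\[
\sum_{t\in\cT}|F_\beta(t)|^2\ll N\max_{t\in\cT}\sum_{t'\in\cT}\bigg|\sum_{N<n\le2N}n^{i(t-t')}\bigg|\ll N^2L.
\]
By \eqref{mobius}, the quantity \eqref{rest} is therefore $O(P^2L^{1-2A'})$ for every fixed $A'$. We conclude that $I_\chi\ll P^2B^{-40}$, which is enough by \eqref{TI}.
\end{proof}

\section{The minor arcs}

In this section we use only that $\alpha$ and $\beta$ are real, bounded by $1$, and supported on the rough integers in their ranges. So we may assume that $M\le N$. The auxiliary primes, the Diophantine restriction, the tensor product estimate, and the comparison of high moments with a model of random lines are all adapted from \cite{O1}.

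Put $J=\lfloor L^{1/4}\rfloor$, $\kappa=\binom JK$, and $\Gamma=(2L^K)^JY$. Then $L^{K/4}\ll\kappa\le B^{1/4}$ and $\log\Gamma\ll L^{1/4}y$. Let $\cC$ be the set of products of $J$ distinct members of $\cS$. Call $c_1,c_2\in\cC$ \emph{neighbors} if $D=\gcd(c_1,c_2)$ has exactly $J-K$ prime factors, and in that case write $b_i=c_i/D$. Each $c$ has at most $\kappa B$ neighbors. Every coprime pair $b_1,b_2\in\cB$ arises from the same number $n_0$ of pairs of neighbors. Counting all pairs of neighbors gives $n_0(\#\cB)^2\ge\kappa\binom{\#\cS-J}K\#\cC$, whence
\begin{equation}\label{n0}
n_0\gg\kappa\,\#\cC/B.
\end{equation}

A \emph{state} is a triple $s=(c,p,z)$, where $c\in\cC$, $p\in\cP$, and $z=(u,v)$ is a primitive integer vector with $u>0$ and $c\mid u$. It is \emph{active} if also $p\mid u$. If $c_1,c_2$ are neighbors, $p_1\in\cP_1$, and $p_2\in\cP_2$, put
\[
W(s_1,s_2)=\psi(t/Y)\int_\fm e(\theta(t-b_1p_1+b_2p_2))\,d\theta,\qquad t=\frac{\det(z_1,z_2)}D.
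\]
For all other pairs put $W(s_1,s_2)=0$. Transposing $W$ amounts to exchanging $\cP_1$ and $\cP_2$. We have $|W|\le1$ and
\begin{equation}\label{W01}
|W|\ll W_0+(Q^3/Y)W_1,
\end{equation}
where $W_0$ and $W_1$ indicate those pairs of the first kind with $t=b_1p_1-b_2p_2$ and with $\psi(t/Y)\ne0$, respectively.

Let $f(s)=\alpha(u/cp)\beta(v)$ if $s$ is active, and $f(s)=0$ otherwise. Then
\begin{equation}\label{lift}
n_0\Sigma(\fm)=\sum_{s_1,s_2}f(s_1)W(s_1,s_2)f(s_2),\qquad \sum_sf(s)^2\ll PX\,\#\cC.
\end{equation}
To see the identity, write $n_1=m_1v_2$ and $n_2=m_2v_1$ in the two convolutions and take $z_i=(c_ip_im_i,v_i)$. We need only check that $z_i$ is primitive for each nonzero term. Since $v_i$ is rough, a common prime factor of the coordinates would exceed $Y^2$ and divide $t=a_1n_1-a_2n_2$. This forces $t=0$, which is impossible because $n_1,n_2$ are rough and $a_1\ne a_2$.

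For a primitive $z=(u,v)$ with $u>0$, let $z^*=(u^*,v^*)$ be the integer vector with $\det(z,z^*)=1$ and $0\le u^*<u$. Put
\[
\rho(z)=u^*/u,\qquad \fl_\ell(z)=\{(i,j)\in(\Z/\ell\Z)^2\colon iu+ju^*=0\}.
\]
Thus $\fl_\ell(z)$ is one of the $\ell+1$ lines through the origin. The first coordinate of $iz+jz^*$ is $u(i+j\rho(z))$, and it is divisible by $\ell$ exactly when $(i,j)\in\fl_\ell(z)$. For $M\le U\le\Gamma M$, let $\cZ(U)$ be the set of primitive vectors in $(U,2U]\times(N,2N]$.

\begin{lemma}\label{equi}
Let $I\subset[0,1)$ be an interval, let $q$ be squarefree, and choose a line for each $\ell\mid q$. The proportion of $z\in\cZ(U)$ for which $\rho(z)\in I$ and each $\fl_\ell(z)$ is the chosen line is
\[
|I|\prod_{\ell\mid q}\frac1{\ell+1}+O(q^2x^{-1/30}).
\]
\end{lemma}

\begin{proof}
The lines confine $(u,u^*)$ to $\phi(q)$ primitive residue pairs modulo $q$. Fix one of these, and fix $u$. Then $u^*\equiv-\bar v\pmod u$ must lie in a progression $\mathcal I\subset[0,u)$ with difference $q$. The normalized Fourier coefficients of $\mathcal I$ modulo $u$ have absolute sum $O(q\log u)$. We complete the sum over $v$ and use Weil's bound $|S(a,b;u)|\le\tau(u)(a,u)^{1/2}u^{1/2}$ for Kloosterman sums \cite[Chapter 11]{IK}. The number of admissible $v$ is then
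\[
\frac Nu\,\#\{u^*\in\mathcal I\colon(u^*,u)=1\}+O(qu^{0.51}).
\]
Now sum over $u$ and over the residue pairs, detecting coprimality with the M\"obius function. The total is
\[
NU|I|\frac{\phi(q)}{q^2}\prod_{\ell\nmid q}\Big(1-\frac1{\ell^2}\Big)+O(qN\log U+q^2U^{1.51}).
\]
The main term equals $(6/\pi^2)NU|I|\prod_{\ell\mid q}(\ell+1)^{-1}$. Since $x^{1/10}\le U\le\Gamma N$, the lemma follows on dividing by the case $q=1$, $I=[0,1)$.
\end{proof}

For $c\in\cC$, let $\cJ(c)$ consist of
\begin{itemize}
\item the integers $Dt$, where $D\mid c$, $\omega(D)=J-K$, and $1\le|t|\le Y^{1/3}$, and
\item the differences of two distinct neighbors of $c$.
\end{itemize}
This is a set of $O(\kappa Y^{1/3})$ nonzero integers of absolute value at most $\Gamma$. Call the state $(c,p,z)$ \emph{bad} if some integer vector $z'=(u',v')$ has $\det(z,z')\in\cJ(c)$ and $|u'|\le Y^{-2/3}u$. Otherwise call it \emph{good}. Equivalently, the state is bad if $j\rho(z)$ is within $Y^{-2/3}$ of an integer for some $j\in\cJ(c)$. So for each $c$, the bad values of $\rho$ form a union of at most $\Gamma^{O(1)}$ intervals, of total length $O(\kappa Y^{-1/3})$.

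\begin{lemma}\label{lattice}
Let $(c,p,z)$ be good, let $D\mid c$ with $\omega(D)=J-K$, and let $\Lambda_D=D\Z\times\Z$. Consider the vectors $z'\in\Lambda_D$ with $u'\ll u$ and $\det(z,z')\ll DY$.
\begin{enumerate}
\item[(a)] In a suitable basis of $\Lambda_D$ their coordinates are $O(X_1)$ and $O(X_2)$, where $X_1X_2\asymp Y$ and $X_2\le X_1\le Y^{2/3}$.
\item[(b)] A coset of a sublattice of index $m$ in $\Lambda_D$ contains $O(Y/m+Y^{2/3})$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
The unit ball of the norm $\max\{|u'|/u,\ |\det(z,z')|/(DY)\}$ has area $4DY$. By Minkowski's second theorem, the successive minima of $\Lambda_D$ satisfy $\lambda_1\lambda_2\asymp1/Y$. Suppose that a nonzero $z'\in\Lambda_D$ had norm at most $Y^{-2/3}$. It would not be parallel to the primitive vector $z$, so $\det(z,z')=Dt$ with $1\le|t|\le Y^{1/3}$, and the state would be bad. Hence $\lambda_1>Y^{-2/3}$, and a reduced basis gives (a) with $X_i=1/\lambda_i$.

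A sublattice of index $m$ has minima with $\lambda_1'\ge\lambda_1$ and $\lambda_1'\lambda_2'\asymp m/Y$. Each of its cosets has $\ll(1+1/\lambda_1')(1+1/\lambda_2')$ points of bounded norm, which gives (b).
\end{proof}

In the next two lemmas, $W$ is restricted to an arbitrary finite set $\cV$ of good states, active or not, whose first coordinates $u$ are all within a fixed factor of one another. For $p\in\cP$ and a line $\fl$ modulo $p$, let $\Pi_{p,\fl}$ be the coordinate projection onto the states $(c,p,z)\in\cV$ with $z\bmod p\in\fl$. Norms of matrices are operator norms.

\begin{lemma}\label{norms}
For all primes $p,p'\in\cP$ and lines $\fl,\fl'$, we have
\[
\|W\|\ll P,\qquad \|W\Pi_{p,\fl}\|^2+\|\Pi_{p,\fl}W\|^2\ll\kappa P,\qquad \|\Pi_{p,\fl}W\Pi_{p',\fl'}\|\ll1.
\]
\end{lemma}

\begin{proof}
We begin with the last two estimates. Fix $s_1$, and let $\sum'$ denote a sum over the $s_2$ with $p_2=p$ and $z_2\bmod p\in\fl$. We claim that
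\begin{equation}\label{rows}
\sum_{s_2}W_0\ll\kappa P,\qquad {\sum_{s_2}}'W_0\le1,\qquad
\sum_{s_2}W_1\ll\kappa BPY,\qquad {\sum_{s_2}}'W_1\ll\kappa BY^{2/3}.
\end{equation}
The bounds for $W_1$ follow from Lemma \ref{lattice}(b) with $m=1$ and $m=p$.

For the first bound, fix $D$ and $b_2$, in at most $\kappa B$ ways. We have $b_2\mid u_2/D$, so the equation $t=b_1p_1-b_2p_2$ gives $(u_1/D)v_2\equiv b_1p_1\pmod{b_2}$. As $b_1p_1$ is coprime to $b_2$, this confines $z_2$ to one coset of $b_2\Lambda_D$. There are thus $O(Y/B^2)$ choices for $z_2$, and each determines $p_2$.

For the second bound, note that $\det(z_1,z_2)=c_1p_1-c_2p$ is congruent to the nonzero residue $c_1p_1$ modulo $p$. This determines $z_2$ modulo $p$ within $\fl$. So two contributing states $s_2,\tilde s_2$ satisfy $z_2-\tilde z_2=pz'$ for an integer vector $z'$, with $\det(z_1,z')=\tilde c_2-c_2$ and $u'\ll u_1/P$. Since $s_1$ is good, $c_2=\tilde c_2$. Then $z'$ is an integer multiple of $z_1$ with $|u'|<u_1$, so $z'=0$.

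This proves \eqref{rows}, and the same bounds hold for columns. The squared norm of a matrix is at most its largest absolute row sum times its largest absolute column sum. So by \eqref{W01},
\[
\|W\Pi_{p,\fl}\|^2\ll\kappa P(1+\kappa B^2Q^6Y^{-1/3})\ll\kappa P,\qquad
\|\Pi_{p,\fl}W\Pi_{p',\fl'}\|\ll1+\kappa BQ^3Y^{-1/3}\ll1,
\]
and $\Pi_{p,\fl}W$ is treated symmetrically.

To bound $\|W\|$, it suffices to show that the block belonging to given neighbors $c_1,c_2$ has norm $O(Y\log Y/Q)$, since $\kappa BY\log Y/Q\ll P$. The bilinear form of this block at vectors $f_1,f_2$ is
\[
\int_\fm\sum_{z_1,z_2}\hat f_1(\theta,z_1)\hat f_2(-\theta,z_2)\psi(t/Y)e(\theta t)\,d\theta,\qquad
\hat f_i(\theta,z)=\sum_pf_i(c_i,p,z)e(-\theta b_ip).
\]
By Parseval's identity, it is enough to prove the same norm bound for the matrix $(\psi(t/Y)e(\theta t))_{z_1,z_2}$, for each $\theta\in\fm$.

Let $u_0$ be the first coordinate of some state in $\cV$, and sort the vectors by their slopes $v/u$ into intervals of length $DY/u_0^2$. An entry vanishes unless the two intervals are $O(1)$ places apart, so we may consider a single such pair of intervals. Lemma \ref{lattice}(a), applied at any one of the vectors $z_1$ present, gives coordinates $i\ll X_1$, $j\ll X_2$ for all the vectors present. In these coordinates $t=\pm(i_1j_2-i_2j_1)$.

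Write $\psi(t/Y)=\int\hat\psi(\xi)e(\xi t/Y)\,d\xi$. The range $|\xi|>Q$ trivially contributes $O(Y/Q)$ to the norm. For $|\xi|\le Q$, put $\theta'=\theta+\xi/Y$. By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\le Y/Q$ and $|\theta'-a/q|\le Q/(qY)$, and $q>Q$ because $\theta\in\fm$. On the full box of coordinates, the matrix $(e(\theta't))$ is, up to a permutation of columns, the tensor product of $(e(\pm\theta'ij))_{i,j}$ with its conjugate transpose. By the usual estimate for bilinear exponential sums \cite[Chapter 13]{IK}, its norm is
\[
\|(e(\theta'ij))_{i,j}\|^2\ll\Big(\frac{X_1X_2}q+X_1+X_2+q\Big)\log Y\ll\frac{Y\log Y}Q.
\]
Passing to a submatrix does not increase the norm, so the proof is complete.
\end{proof}

We shall use the matrix Chernoff inequality of Tropp \cite[Theorem 1.1]{T} in the following form. Let $A_i$ be finitely many independent random positive semidefinite $n\times n$ matrices with $\|A_i\|\le a$, and let $m=\|\sum\mathbb EA_i\|$. Then for $\sigma\ge m$, the probability that $\|\sum A_i\|\ge\sigma$ is at most $n(em/\sigma)^{\sigma/a}$. In particular,
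\begin{equation}\label{chernoff}
\Big\|\sum A_i\Big\|\le e^2m+La\quad\text{with probability at least }1-ne^{-L}.
\end{equation}

\begin{lemma}\label{random}
Choose lines $\fl_p$ for $p\in\cP$ independently and uniformly, and put $\Pi_i=\sum_{p\in\cP_i}\Pi_{p,\fl_p}$. Then $\|\Pi_1W\Pi_2\|^2\ll L\kappa$ with probability $1-O(P^2e^{-L}\#\cV)$.
\end{lemma}

\begin{proof}
A primitive vector lies in $\fl_p$ with probability $1/(p+1)$. For any fixed matrix $F$, we may therefore apply \eqref{chernoff} to the matrices $F\Pi_{p,\fl_p}F^*$, with $m\le\|F\|^2/P$. This gives
\[
\|F\Pi_i\|^2\ll\|F\|^2/P+L\max_{p,\fl}\|F\Pi_{p,\fl}\|^2
\]
with probability at least $1-e^{-L}\#\cV$.

Take $i=2$, and let $F$ be $W$ or one of the $O(P^2)$ matrices $\Pi_{p,\fl}W$. By Lemma \ref{norms}, outside an event of acceptable probability we have
\[
\|W\Pi_2\|^2\ll L\kappa P,\qquad \max_{p,\fl}\|\Pi_{p,\fl}W\Pi_2\|^2\ll\kappa+L\ll\kappa.
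\]
Since $\Pi_1$ is independent of $\Pi_2$, we may now fix $\Pi_2$ and take $i=1$ and $F=(W\Pi_2)^*$. The lemma follows.
\end{proof}

Next we pass from random lines to actual divisibility. Let $C_1=2^{K+3}$. For a primitive $z$ with $u>0$, let $\cV(z)$ be the set of good states $(c,p,iz+jz^*)$ with
\begin{equation}\label{window}
|j|\le\Gamma,\qquad 1/C_1\le i+j\rho(z)\le C_1.
\end{equation}
Let $W_z$ be the restriction of $W$ to the active states in $\cV(z)$, and put $R=\lceil\sqrt L\,\rceil$.

\begin{lemma}\label{most}
We have $\|W_z\|^2\ll L\kappa$ for all but $O(UNe^{-R})$ vectors $z\in\cZ(U)$.
\end{lemma}

\begin{proof}
Label the states by $(c,p,i,j)$, where $i$ and $j$ are coprime. There are at most $\Gamma^{O(1)}$ possible labels, and an entry of $W$ depends only on the two labels. A label occurs in $W_z$ exactly when $(i,j)\in\fl_\ell(z)$ for all $\ell\mid cp$, the inequalities \eqref{window} hold, and the state is good.

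Write $\rho=\rho(z)$. The state is bad exactly when there are integers $i',j'$ with
\[
ij'-i'j\in\cJ(c),\qquad |i'+j'\rho|\le Y^{-2/3}(i+j\rho).
\]
Since $ij'-i'j=(i+j\rho)j'-(i'+j'\rho)j$, any such $i',j'$ are $O(\Gamma)$. Hence $[0,1)$ splits into at most $\Gamma^{O(1)}$ intervals, which we call cells, such that on each cell neither \eqref{window} nor goodness depends on $\rho$. In particular, $W_z$ is a function of the cell containing $\rho(z)$ and of the lines $\fl_\ell(z)$ for $\ell\in\cS\cup\cP$.

Let $\widetilde W$ be the matrix defined by the same rules when $\rho$ and all of these lines are independent and uniformly distributed. Condition on a cell of positive length and on the lines for $\ell\in\cS$. These data belong to some primitive vector $z$, not necessarily in $\cZ(U)$: take large coprime $u,u^*$ in suitable residue classes with $u^*/u$ in the cell, and solve for $v,v^*$. The change of basis to $z,z^*$ permutes the lines modulo each $p$. So apart from zero rows and columns, $\widetilde W$ is distributed as the matrix of Lemma \ref{random} for $\cV=\cV(z)$. Using the trivial bound on the exceptional event, we obtain
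\[
\mathbb E\operatorname{tr}(\widetilde W\widetilde W^*)^R\le\Gamma^{O(1)}(C_2L\kappa)^R+\Gamma^{O(R)}e^{-L}
\]
for a constant $C_2\ge1$. The last term is $o(1)$, since $\Gamma^{O(R)}=x^{o(1)}$.

When expanded, this trace is a sum of at most $\Gamma^{O(R)}$ terms. Each is a constant of modulus at most $1$ times the indicator of an event that prescribes the cell of $\rho$ and the lines at the primes dividing some squarefree $q\le\Gamma^{O(R)}$. By Lemma \ref{equi}, the average of $\operatorname{tr}(W_zW_z^*)^R$ over $z\in\cZ(U)$ differs from the expectation above by $o(1)$. By Markov's inequality, the proportion of $z$ with $\|W_z\|^2>e^2C_2L\kappa$ is at most $\Gamma^{O(1)}e^{-2R}\le e^{-R}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minor}]
We first remove from \eqref{lift} the terms in which $s_1$ is bad. Fix $c_1,p_1,c_2,p_2$, and $t\ll Y$. A nonzero term has $z_1\in\cZ(U)$ with $U=c_1p_1M$, and $z_2=iz_1+Dtz_1^*$ with $i+Dt\rho(z_1)\asymp1$ and $\gcd(i,Dt)=1$. Split the bad values of $\rho$ into at most $\Gamma^{O(1)}$ intervals, on each of which only $O(1)$ values of $i$ are possible. Given $i$, the conditions $c_1p_1\mid u_1$ and $p_2\mid u_2$ prescribe $\fl_\ell(z_1)$ for every $\ell\mid c_1p_1p_2$. By Lemma \ref{equi}, whose error term is negligible here, the number of pairs $z_1,z_2$ is
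\[
\ll UN\,\frac{\kappa Y^{-1/3}}{c_1p_1p_2}\le\frac{\kappa XY^{-1/3}}P.
\]
The bound \eqref{W01} sums to $O(Q^3)$ over $t$, and there are at most $\kappa BP^2\#\cC$ choices of $c_1,p_1,c_2,p_2$. So these terms contribute
\[
\ll\kappa^2BQ^3Y^{-1/3}PX\,\#\cC\ll PX\,\#\cC
\]
in absolute value. By symmetry, so do the terms in which $s_2$ is bad.

In the remaining terms, $z_1$ lies in one of $O(J)$ disjoint sets $\cZ(U)$. Fix one, and divide the real line into intervals $I$ of length $\Gamma/(16C_1U^2)$. A nonzero term has $1/C_1\le u_2/u\le C_1$ for every $u\in(U,2U]$, and $\det(z_1,z_2)\ll DY\le\Gamma/B$. So if the slope of $z_1$ lies in $I$, then the slope of $z_2$ lies in $I$ or in an adjacent interval. For each $I$ that occurs, choose a vector $z_I\in\cZ(U)$ with slope in $I$. Then $|\det(z_I,z_i)|\le\Gamma$ for $i=1,2$, so both states lie in $\cV(z_I)$.

The terms belonging to $I$ thus contribute at most $\|W_{z_I}\|$ times the sum of $f(s)^2$ over the states with slope in $I$ or an adjacent interval. The intervals for which $z_I$ satisfies the bound of Lemma \ref{most} therefore contribute $O((L\kappa)^{1/2}PX\,\#\cC)$ in all. Since the $z_I$ are distinct, the other intervals contribute at most $UNe^{-R}\Gamma^{O(1)}\ll X$. By \eqref{n0} and \eqref{lift}, we conclude that
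\[
\Sigma(\fm)\ll\frac{J(L\kappa)^{1/2}PX\,\#\cC}{n_0}\ll\frac{L^{3/4}XY}{\kappa^{1/2}}\ll XYL^{1-K/8}.\qedhere
\]
\end{proof}

\section{Finer estimates}

Theorem \ref{main} has the precision of \eqref{V1}, and one may ask for the order of magnitude of $V_k(x)$, as Ford obtained for $k=1$. In \eqref{product} the main term comes entirely from $d_1$, while the factors with $i\ge2$ are at most $\exp(O(y^{2/5}))$. We expect that for $k\ge3$ the multiplier $d_2$ in fact contributes a factor $\exp(y^{1/4+o(1)})$, with smaller factors from the later multipliers. We have not proved this. Detecting such terms would first require a much more accurate count of the coincidences among the numbers $\phi(r)$ than Lemma \ref{gcd} provides.

\end{document}
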